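# Ramsey Colorings and Graph Codes with Small Explicit Exponents

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct, in deterministic time $n^{2+o(1)}$, an $n\times n$ binary matrix with no constant $K\times K$ submatrix for $K=(\log n)^{18}$. The best previous bound for explicit bipartite Ramsey graphs, due to Li, is $(\log n)^c$ for an unspecified constant $c$. We also construct a three-coloring of the complete graph with no monochromatic clique of size $(\log n)^{5+\epsilon}$. In the graph metric, these are two-dimensional linear codes of very high distance. Both constructions threshold a sum of inner products, and neither uses non-malleable extractors.

## 1 Introduction

This paper concerns the high-distance end of the theory of error-correcting graph codes. A linear space of graphs on $n$ vertices has *graph distance* greater than $n-K$ if no nonzero member has an independent set of size $K$. A linear space of $n\times n$ matrices has *directed distance* greater than $n-K$ if no nonzero member has a zero $K\times K$ submatrix.

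Kopparty, Potukuchi and Sha [KPS] single out the case of small $K$ as especially difficult, because it contains the problem of constructing Ramsey graphs. The difficulty is present already in dimension two.

- A two-dimensional binary graph code of distance greater than $n-K$ is equivalent to a three-coloring of the edges with no monochromatic $K$-clique. The nonzero codewords are the complements of the color classes.
- The span of a binary matrix $M$ and the all-ones matrix has dimension two and directed distance greater than $n-K$ exactly when $M$ has no constant $K\times K$ submatrix. Such an $M$ is a *bipartite Ramsey graph*, or a *two-source disperser*.

### 1.1 Distance and prior work

Random colorings achieve $K=O(\log n)$, and Erdős asked for a construction that matches them. Frankl and Wilson [FW] obtained $K=2^{O(\sqrt{\log n\log\log n})}$ for graphs. The bipartite problem is harder and long stood at $K\approx\sqrt n$.

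Work on extractors, including [BRSW, CZ, BDT], led to Li's bound $K=(\log n)^c$ [Li23]. Recent accounts [IM, Li26] list this as the best known, and we know of no published value for $c$. Gamarnik [Gam] showed that explicit restricted isometries with nearly optimal parameters would give three-colorings with $K=O(\log^2n)$. Such matrices are not known.

Among graph codes, the dual-BCH codes of [KPS] have large dimension but need $K$ of order at least $\sqrt n$. Chen, Cheraghchi and Shagrithaya [CCS] attain the optimal directed rate when $K$ is linear in $n$.

### 1.2 Results

Fix $0<\epsilon<1/2$ and let $n$ be sufficiently large.

**Theorem 1.1.** *A deterministic algorithm running in time $n^{2+o(1)}$ outputs a matrix in $\{0,1\}^{n\times n}$ with no constant $K\times K$ submatrix, for some $K\le(\log n)^{17.5+\epsilon}$.*

The entries above the diagonal define a graph with no clique or independent set of size $2K$. They also define a tournament with no transitive subtournament of size $2K$.

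**Theorem 1.2.** *A deterministic algorithm running in time $n^{2+o(1)}$ outputs a three-coloring of the edges of the complete graph on $n$ vertices with no monochromatic $K$-clique, for some $K\le(\log n)^{5+\epsilon}$. Equivalently, it outputs a two-dimensional binary linear graph code of distance greater than $n-K$.*

In the terminology of [KPS], these constructions are explicit. We do not show that they are strongly explicit, as Li's construction is.

### 1.3 Techniques

Let $L=\log n$. We encode each vertex by a Parvaresh–Vardy code, attach vectors to its symbols, and color a pair according to the sum $T$ of the resulting inner products. We show that on every large set, $T$ has small mean and large variance.

1. **Few bad positions.** On any fixed set of vertices, most positions of the code carry entropy [GUV]. The others contribute little to the sum. This is the reason majority works in [BDT], which builds on [CZ].
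2. **Three levels of inner vectors.** As in code concatenation, we find the inner vectors by search. In the time available we can test only sets of about $L$ symbols, which certifies bias about $L^{-1/2}$. We need bias below $1/L$. We therefore tensor vectors attached to three nested labels, so that the gains multiply as they do for block sources. The middle label occasionally lacks entropy. In that case the first level absorbs it without loss.
3. **Variance from rank.** For three colors we use a robust form of the trace-versus-rank inequality, which also underlies [Gam]. In the bipartite case we prove that the vectors of any $K$ vertices nearly span the whole space, with controlled singular values. This is a real analogue of the subspace-evasive approach proposed by Pudlák and Rödl [PR].

### 1.4 Concluding thoughts and questions

Erdős's problem remains open, and we do not expect either exponent to be optimal. It would be interesting to remove the search and obtain these exponents strongly explicitly. Another question is whether linear codes of the same distance can be constructed with dimension close to $K^2/2$.

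**Organization.** Section 2 fixes notation. Sections 3 and 4 construct the labels and the vectors. Section 5 proves Theorem 1.2 as a warmup, and Section 6 proves Theorem 1.1.

## 2 Notation and tools: Basics

Logarithms are binary and $L=\log n$. We write $A\lesssim B$ for $A\le(\log L)^{O(1)}B$. Let $r$ be the least power of two that is at least $L^{\epsilon/1000}$. Thus any positive power of $r$ dominates the factors hidden by $\lesssim$. Put
$$d=\lfloor L/\log^{30}L\rfloor,\qquad P_t=r^{100}d^{(t+1)/2}\quad(t=1,2).$$

The remaining parameters depend on the theorem.

| | $q$ is the least power of two at least | $K$ |
|---|---|---|
| Theorem 1.2 | $L^2r^{1/4}$ | $q^2P_1$ |
| Theorem 1.1 | $L^4r^{14}$ | $\lceil q^4P_2\rceil$ |

In both cases $K$ obeys the claimed bound and $K\ge\max(q^2P_1,q^3/L)$.

We use four standard facts. Below, $\xi$ is a vector of independent uniform signs and $p\ge2$.

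- **Hanson–Wright [RV].** If $W$ has zero diagonal, then $\|\xi^TW\xi\|_p=O(\sqrt p\|W\|_F+p\|W\|_{op})$.
- **Bonami [OD, Chapter 9].** A polynomial $f(\xi)$ of degree $k$ satisfies $\|f\|_p\le p^{k/2}\|f\|_2$.
- **Limited independence.** One can efficiently generate $N$ signs that are $J$-wise independent from a key of $O(J\log N)$ bits.
- **Balancing.** Given $M$ vectors in $[-B,B]^N$, the method of conditional expectations finds a sign vector whose inner product with each of them is $O(B\sqrt{N\log 2M})$. It takes time $M\cdot\mathrm{poly}(N,\log M)$.

## 3 Labels: Parvaresh–Vardy codes

Let $E\in\mathbb F_q[Y]$ be irreducible of degree $\ell\ge2$. For a polynomial $f$ of degree less than $\ell$, define
$$\Gamma^{h_0,s}_z(f)=\big((f^{h_0^i}\bmod E)(z)\big)_{0\le i<s}.$$
The next lemma is due to Guruswami, Umans and Vadhan. It holds over any finite field.

**Lemma 3.1 [GUV].**

*(a) If $|S|\le2^s$, then $\sum_z|\Gamma^{2,s}_z(S)|\ge(q-\ell s)|S|$.*

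*(b) Let $h\le h_0$, and let $\mathcal T\subseteq\mathbb F_q\times\mathbb F_q^s$ have size less than $Ah^s$. Then fewer than $h_0^s$ polynomials $f$ have $(z,\Gamma_z^{h_0,s}(f))\in\mathcal T$ for at least $A+\ell sh$ values of $z$.*

*Proof.* Part (a) is their expansion theorem with $h=2$. We recall the argument for (b).

Choose a nonzero $F(Y,Y_0,\dots,Y_{s-1})$ vanishing on $\mathcal T$, of degree less than $A$ in $Y$ and less than $h$ in each $Y_i$. Since $E$ has no roots, we may divide by powers of $E$ and assume $E\nmid F$. For each $f$ in question, substituting $Y_i=f^{h_0^i}\bmod E$ gives a polynomial in $Y$ with more roots than its degree, so it is zero. Hence $f$ is a root, in the field $\mathbb F_q[Y]/(E)$, of $F(Y,Z,Z^{h_0},\dots,Z^{h_0^{s-1}})$. This is a nonzero polynomial in $Z$ of degree less than $h_0^s$. ∎

Our vertices are $n$ distinct polynomials over $\mathbb F_q$ of degree less than $\ell=\lceil L/\log q\rceil$. At each *position* $z\in\mathbb F_q$, a vertex $x$ has a long label and a short label:
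$$c_z(x)=\Gamma_z^{2,\lceil\log K\rceil}(x)\in\Sigma,\qquad b_z(x)=\Gamma_z^{q,2}(x)\in\mathbb F_q^2.$$
Here $\log|\Sigma|=O(\log^2L)$. The short label consists of two coordinates of the long one, and its first coordinate is $x(z)$.

Fix a set $S$ of $K$ vertices. A vertex of $S$ is *unique* at $z$ if no other vertex of $S$ shares its long label. The fibers of $b_z$ in $S$ are called *buckets*. A bucket is *$m$-heavy* if it has more than $K/m$ elements. A vertex is *$m$-good* at $z$ if it is unique and its bucket is not $m$-heavy.

**Lemma 3.2.** *For every such $S$ and every $m\ge1$:*

*(a) the number of pairs $(x,z)$ with $x$ not unique at $z$ is $\lesssim LK$;*

*(b) the number of pairs $(x,z)$ with $x$ in an $m$-heavy bucket at $z$ is $\lesssim L\sqrt m\,K$;*

*(c) the sum of $|B|^2$, over all positions and all buckets $B$ that are not $m$-heavy, is $\lesssim LK^2/\sqrt m$.*

*Proof.* Part (a) follows from Lemma 3.1(a).

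For (b), write the count as $NK$. There are at most $Nm$ heavy buckets in all. Put $h=\lceil2\sqrt m\rceil$. If $h>q$, the claim is trivial. Otherwise apply Lemma 3.1(b) to the heavy buckets, with $A=\lfloor N/4\rfloor+1$. This gives
$$N\le N/4+1+2\ell h+q^3/K,$$
and so $N\lesssim L\sqrt m$.

For (c), group the buckets by size into ranges $(2^{-j-1}K/m,\,2^{-j}K/m]$, apply (b) to each range, and sum the geometric series. ∎

We also encode the long labels. Identify $\Sigma$ with a set of polynomials over $\mathbb F_r$ of degree less than $\lceil\log|\Sigma|\rceil$. For $w\in\mathbb F_r$, let $\pi_w=\Gamma^{r,44}_w$. An element of $Z\subseteq\Sigma$ is *$m$-crowded* at $w$ if more than $|Z|/m$ elements of $Z$ share its value of $\pi_w$.

**Lemma 3.3.** *Apart from at most $r^{44}$ exceptions, each element of $Z$ is $r^{10}$-crowded at $\lesssim r^{1/4}$ values of $w$.*

*Proof.* There are fewer than $r^{11}$ crowded pairs $(w,\pi_w(c))$. Apply Lemma 3.1(b) over $\mathbb F_r$ with $A=1$ and $h=\lceil r^{1/4}\rceil$. ∎

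## 4 Inner vectors: A three-level tensor code

A *channel* is a pair $\rho=(z,w)\in\mathbb F_q\times\mathbb F_r$. There are $Q=qr$ channels. In channel $\rho$, a vertex $x$ has three nested labels, each with an associated dimension.

| Level | Label | Dimension |
|---|---|---|
| 1 | $b_z(x)$ | $d_1=d$ |
| 2 | $(b_z(x),\pi_w(c_z(x)))$ | $d_2=r^4$ |
| 3 | $c_z(x)$ | $d_3=d$ |

For each channel, level $i$, *side* $\alpha\in\{0,1\}$ and label, we will choose a vector in $\{\pm d_i^{-1/4}\}^{d_i}$. Write $v^\alpha_{\rho,i}(x)$ for the vector attached to the label of $x$, and put
$$V^\alpha_\rho(x)=v^\alpha_{\rho,1}(x)\otimes v^\alpha_{\rho,2}(x)\otimes v^\alpha_{\rho,3}(x).$$
This vector has dimension $D=d^2r^4$ and squared norm $\sqrt D$.

The *factor* $g_{\rho,i}^{\alpha\alpha'}(x,y)$ is $\langle v^\alpha_{\rho,i}(x),v^{\alpha'}_{\rho,i}(y)\rangle$, except that it is set to zero when the sides are equal and the labels are equal. Let $\Pi_\rho^{\alpha\alpha'}$ be the product of the three factors. Then
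$$\Pi^{01}_\rho(x,y)=\langle V^0_\rho(x),V^1_\rho(y)\rangle,\qquad \Pi^{\alpha\alpha}_\rho(x,y)=\mathbf 1[b_z(x)\ne b_z(y)]\,\langle V^\alpha_\rho(x),V^\alpha_\rho(y)\rangle.$$
When only one side is involved, we omit the superscripts.

### 4.1 Finding the vectors

**Lemma 4.1.** *In time $n^{o(1)}$ one can find vectors with the following properties.*

*(P1) Every factor has absolute value at most $\kappa=\log^2L$, on all pairs of labels.*

*(P2) Fix a side. Let $\Pi$ be a product of distinct factors from at most two channels, and call one of them, $g_{\rho,i}$, active. Let $X$ and $Y$ each consist of at most $d_i$ vertices with distinct active labels. Then the $X\times Y$ matrix of $\Pi$ has operator norm $\lesssim\sqrt{d_i}$.*

*(P3) Fix a side and a channel $\rho=(z,w)$. If each value of $b_z$ occurs at most $\mu$ times in $X$, then*
$$\sum_{x,y\in X}\Pi_\rho(x,y)^2\le(1+o(1))|X|^2+(\log L)^{O(1)}\mu|X|.$$

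*Proof.* For each channel, level and side, use an independent key to generate $J$-wise independent signs, where $J=\lceil d\log^{22}L\rceil$. Each key has $o(L)$ bits. We list bad events in terms of labels, rather than vertices.

*For (P1).* The bad events are the violations of (P1). Each has probability at most $2\exp(-\kappa^2/2)$, and there are $2^{O(\log^2L)}$ of them.

*For (P2).* There are $2^{O(d_i\log^2L)}$ choices of $\Pi$ and of the labels of $X$ and $Y$. For each choice, the bad event is that the inactive factors obey (P1) but the norm is too large.

Condition on the inactive keys, and take unit vectors $f,f'$ from $1/4$-nets of size at most $9^{d_i}$. Then
$$f^T\Pi f'=d_i^{-1/2}\,\xi^T(W\otimes I_{d_i})\,\xi,$$
where $W$ is indexed by active labels, has zero diagonal, and satisfies $\|W\|_F\le\kappa^5$. Take an even $p\approx d_i\log^3L$. Since $2p\le J$, Hanson–Wright applies to the $p$th moment and gives $\|f^T\Pi f'\|_p\lesssim\sqrt{d_i}$. Twice this bound is exceeded with probability at most $2^{-p}$, which suffices for a union bound over the nets and the choices.

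*For (P3).* Let $k=\lceil\log^{21}L\rceil$. Given a set $Y$ of $k$ long labels, call a long label $x$ *excessive* if
$$Z_x:=\sum_{y\in Y}\Pi_\rho(x,y)^2>(1+1/\log L)k.$$
Take long labels $x_1,\dots,x_k$ and a set $Y$ whose $2k$ short labels are all distinct. The bad event is that (P1) holds within $Y$ and every $x_j$ is excessive. It involves at most $2kd\le J$ signs from each key, so these signs are fully independent.

Condition on the vectors of $Y$. Each $Z_{x_j}$ is then a polynomial of degree six with mean $k$. For distinct $y,y'\in Y$ we have
$$\mathbb E\big[g_{\rho,i}(x_j,y)^2g_{\rho,i}(x_j,y')^2\big]\le1+2\kappa^2/d_i,$$
and for $y=y'$ this expectation is at most $3$. So the variance of $Z_{x_j}$ is at most $28k$. By Bonami's inequality with $p=\log^3L$, each $x_j$ is excessive with probability at most $2^{-p}$, independently of the others. The bad event therefore has probability at most $2^{-pk}$, and there are $2^{O(k\log^2L)}$ such events.

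In total there are $n^{o(1)}$ bad events, and the expected number that occur is $o(1)$. Each depends on at most six keys, so its conditional probabilities can be computed by enumeration in time $n^{o(1)}$. The method of conditional expectations finds keys avoiding them all. This gives (P1) and (P2).

To deduce (P3), sample $k$ vertices of $X$ independently and let $Y$ be their long labels. Their short labels are distinct except with probability at most $k^2\mu/|X|$. When they are distinct, the excessive vertices use at most $2k$ short labels. Now average $k^{-1}\sum_{x\in X}Z_x$, using $\Pi_\rho^2\le\kappa^6$ in the exceptional cases. ∎

### 4.2 Multiplying the gains

The next lemma extends (P2) to large sets with vector coefficients.

**Lemma 4.2.** *Let $\Pi$ and its active factor be as in (P2). Consider a family of pieces $\beta$, each a set of vertices on which all labels used by $\Pi$ are constant. Attach to $\beta$ a vector $m_\beta$ and a weight $\nu_\beta\ge\max(1,\|m_\beta\|)$, with total weight $L^{O(1)}$. For an active label $\tau$, let $\nu(\tau)$ be the total weight of the pieces with that label, and put*
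$$N(\nu)=d_i^{-1/4}\sum_\tau\nu(\tau)+d_i^{1/4}\Big(\sum_\tau\nu(\tau)^2\Big)^{1/2}.$$
*Then any two such families satisfy*
$$\Big|\sum_{\beta,\beta'}\Pi(\beta,\beta')\langle m_\beta,m'_{\beta'}\rangle\Big|\lesssim N(\nu)N(\nu').$$

*Proof.* Round the weights up to integers, and split $m_\beta$ into $\nu_\beta$ equal vectors of norm at most one. Form layers: layer $j$ takes one vector from each active label with $\nu(\tau)\ge j$. Let $n_j$ be its size. Cut each layer into chunks of size $d_i$ and one smaller chunk.

By (P2), a pair of chunks $C,C'$ contributes $\lesssim\sqrt{d_i|C||C'|}$. Moreover,
$$\sum_C\sqrt{|C|}\le\sum_j\big(n_j/\sqrt{d_i}+\sqrt{n_j}\big).$$
Finally, $\sum_jn_j=\sum_\tau\nu(\tau)$, and Cauchy–Schwarz gives
$$\sum_j\sqrt{n_j}\le\Big(\sum_j1/j\Big)^{1/2}\Big(\sum_jjn_j\Big)^{1/2}\lesssim\Big(\sum_\tau\nu(\tau)^2\Big)^{1/2}.\qquad∎$$

Let $\rho_1,\dots,\rho_t$ be distinct channels, with $t\in\{1,2\}$. Suppose the long labels in each of them are distinct on a set $Z$ of at most $K$ vertices. Apply Lemma 4.2 to singletons and add the diagonal contribution $d^{t/2}|Z|$. For arbitrary signs, we get
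$$\Big\|\sum_{x\in Z}\pm\bigotimes_jv_{\rho_j,3}(x)\Big\|\lesssim d^{-1/4}\big(|Z|+d^{(t+1)/2}\big).\tag{1}$$

Here is the main estimate.

**Lemma 4.3.** *Fix a side and positions $z_1,\dots,z_t$, not necessarily distinct, with $t\in\{1,2\}$. Let $X$ be a set of at most $K$ vertices on which each $c_{z_j}$ is injective. Split $X$ into nonempty cells according to $(b_{z_1},\dots,b_{z_t})$, and give a cell $Z$ the weight $\bar Z=|Z|+P_t$. Put*
$$\bar X=\sum_Z\bar Z,\qquad C(X)=\sum_{j=1}^t\sum_b\Big(\sum_{Z:\,b_{z_j}=b}\bar Z\Big)^2.$$
*Then*
$$\sum_{w_1,\dots,w_t}\Big\|\sum_{x\in X}\pm\bigotimes_jV_{(z_j,w_j)}(x)\Big\|^2\lesssim\frac{r^{t/4}\bar X^2}{d}+r^6d^{(t-1)/2}C(X).$$
*The sum is over tuples that give distinct channels. The signs are arbitrary and may depend on the tuple.*

*Proof.* Fix the tuple, and measure crowdedness within each cell. Sort the vertices into types.

- Type 0 vertices are $r^{10}$-crowded in every channel.
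- Type 1 vertices are not of type 0 and are $r^6$-crowded in no channel.
- The remaining vertices exist only for $t=2$. They are $r^6$-crowded in one channel and not $r^{10}$-crowded in the other. This gives two symmetric types, both called type 2.

By the triangle inequality we may treat each type separately. Write $Z^0$ and $X^0$ for the type 0 vertices of $Z$ and $X$.

Split each cell $Z$ into at most $r^{88}$ *atoms* according to the level-2 labels. Each type is a union of atoms. Give an atom $\zeta$ the weight $|\zeta|+d^{(t+1)/2}$. The added terms total at most $r^{-12}P_t$ in each cell. By (1), the level-3 sum over an atom has norm $\lesssim d^{-1/4}$ times its weight.

For each type we now divide $Z$ into pieces. The contribution of a piece will have the form (outer vector) $\otimes\,m$. The outer vector consists of the level-1 vectors and some of the level-2 vectors. We will bound the norms $\|m\|$ by quantities whose sum over the cell is
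$$\lesssim d^{-1/4}\big(\bar Z/r+|Z^0|\big).\tag{2}$$

*Type 0.* The pieces are the atoms, and all level-2 vectors are outer. Then (2) follows from (1).

*Type 1.* There is one piece, and no level-2 vector is outer. In each channel, every level-2 label has weight at most $r^{-6}\bar Z$. Apply Lemma 4.2 at level 2 to the pairs of atoms whose labels differ in every channel. The other pairs have total product weight at most $2r^{-6}\bar Z^2$, and their level-2 inner products are at most $r^4$. Thus
$$\|m\|^2\lesssim d^{-1/2}\big((r^{-1}\bar Z+r^{-2}\bar Z)^2+r^{-2}\bar Z^2\big),$$
which gives (2).

*Type 2.* Say the vertices are $r^6$-crowded in channel 2. Make the level-2 vector of channel 2 outer, and split according to its label. There are at most $r^6$ pieces. Every atom has weight at most $r^{-10}\bar Z$. For a piece of total weight $\nu$, apply Lemma 4.2 at level 2 of channel 1 and add the diagonal terms. This gives
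$$\|m\|^2\lesssim d^{-1/2}\big(r^{-2}\nu^2+r^{-8}\nu\bar Z\big),\qquad\text{so}\qquad\|m\|\lesssim d^{-1/4}r^{-1}(\nu+r^{-6}\bar Z).$$
Summing over the pieces gives (2).

Now combine all cells. If two pieces have different short labels in every channel, the inner product of their outer vectors is a product of factors. That product vanishes on all other pairs of pieces. So Lemma 4.2, with a level-1 factor active, bounds the contribution of these pairs by
$$\lesssim d^{-1}\big(\bar X/r+|X^0|\big)^2+C(X).$$
For the other pairs, the outer inner product is at most $r^4d^{t/2}$. They contribute $\lesssim r^4d^{(t-1)/2}C(X)$.

Finally, sum over the at most $r^t$ tuples. By Lemma 3.3, all but $2r^{44}$ vertices of each cell have type 0 for only $\lesssim r^{t/4}$ tuples. Hence $\sum|X^0|\lesssim r^{t/4}\bar X$, and so $\sum|X^0|^2\lesssim r^{t/4}\bar X^2$. ∎

For heavy buckets we use only the third level.

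**Lemma 4.4.** *Let $X,Y$ be sets of $K$ vertices and let $1\le m\le q$. Let $h_z(x,y)\in[-1,1]$ depend only on $b_z(x)$ and $b_z(y)$, and let $\sigma_\rho(x),\sigma'_\rho(y)$ be signs. Sum*
$$\sigma_\rho(x)\sigma'_\rho(y)h_z(x,y)\Pi_\rho^{\alpha\alpha'}(x,y)$$
*over all $\rho=(z,w)$ and all $(x,y)\in X\times Y$ such that both vertices are unique at $z$ and at least one is in an $m$-heavy bucket. The absolute value of this sum is $\lesssim r\sqrt{Lm}\,K^2$.*

*Proof.* For each channel the pairs form two rectangles. By symmetry, consider a rectangle $X'\times Y'$ with $X'$ inside the heavy buckets. Split both sets by their level-2 labels. This gives at most $mr^{44}$ parts of $X'$ and at most $q^2r^{44}$ parts of $Y'$.

Bound the first two factors by (P1), and the level-3 sums by (1). Since $q^2P_1\le K$, the rectangle contributes $\lesssim d^{-1/2}(|X'|+mP_1)K$. Sum over channels using Lemma 3.2(b) and $qmP_1\le K$. ∎

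## 5 Warmup: Three colors

In this section we use the parameters for Theorem 1.2 and only side 0. Note that $\sqrt Q=\Theta(Lr^{5/8})$.

For each $z$, go through the long labels $c$ one at a time. Choose signs $(\sigma_{(z,w)}(c))_w$ by balancing against the earlier labels. Writing $\sigma_\rho(x)$ for $\sigma_\rho(c_z(x))$, we obtain
$$\Big|\sum_w\sigma_{(z,w)}(x)\sigma_{(z,w)}(y)\Pi_{(z,w)}(x,y)\Big|\lesssim\sqrt r\qquad\text{for all }x,y,z.\tag{3}$$

**Construction 5.1.** Let
$$T(x,y)=\sum_\rho\sigma_\rho(x)\sigma_\rho(y)\Pi_\rho(x,y).$$
Color the edge $xy$ according to whether $T(x,y)$ lies below, in, or above the interval $[-\sqrt Q/2,\sqrt Q/2]$.

The matrix $T$ is symmetric with zero diagonal, and it can be computed in time $n^{2+o(1)}$.

*Proof of Theorem 1.2.* Fix a set $S$ of $K$ vertices and restrict $T$ to $S\times S$. We show that $|\sum T|=o(K^2\sqrt Q)$, which excludes the two outer colors. We then show that $\|T\|_F\ge(1-o(1))K\sqrt Q$, which excludes the middle color.

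**The mean.** Take $m=\sqrt L$. By (3) and Lemma 3.2(a), terms with a non-unique vertex contribute $\lesssim L\sqrt rK^2$. By Lemma 4.4, the other terms with a vertex in a heavy bucket contribute $\lesssim rL^{3/4}K^2$.

Let $W_z$ be the set of $m$-good vertices at $z$. The remaining contribution of channel $\rho$ is
$$\Big\|\sum_{x\in W_z}\sigma_\rho(x)V_\rho(x)\Big\|^2-\sum_{\text{buckets }B}\Big\|\sum_{x\in W_z\cap B}\sigma_\rho(x)V_\rho(x)\Big\|^2.$$
Apply Lemma 4.3 with $t=1$ to each norm. We have $\bar W_z\le2K$, and Lemma 3.2(c) gives
$$\sum_zC(W_z)\lesssim L^{3/4}K^2+q^3P_1^2\lesssim L^{3/4}K^2.$$
The total is therefore $\lesssim(qr^{1/4}/d+r^6L^{3/4})K^2\lesssim L\sqrt rK^2$. All three contributions are $o(K^2\sqrt Q)$.

**The variance.** Now let $W_z$ be the set of $L^{3/2}$-good vertices. By Lemma 3.2, $\sum_z|S\setminus W_z|=o(qK)$. Define
$$G(x,y)=\sum_{\rho:\ x,y\in W_z}\sigma_\rho(x)\sigma_\rho(y)\langle V_\rho(x),V_\rho(y)\rangle.$$
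This matrix is positive semidefinite, has rank at most $QD$, and has trace $(1-o(1))KQ\sqrt D$. Write
$$T=G-\Delta-F+N.$$
Here $\Delta$ is the diagonal of $G$. The matrix $F$ collects the off-diagonal terms of $G$ with $b_z(x)=b_z(y)$. The matrix $N$ collects the terms of $T$ with a vertex outside $W_z$.

First, $\|\Delta\|_F^2\le KQ^2D=o(K^2Q)$.

Next, $\Pi_\rho$ is a difference of two Gram matrices of vectors with squared norm $\sqrt D$. Its restriction to a rectangle $X'\times Y'$ therefore has nuclear norm at most $2\sqrt{D|X'||Y'|}$. By Cauchy–Schwarz,
$$\|N\|_*\le4\sqrt{DK}\sum_\rho\sqrt{|S\setminus W_z|}=o(KQ\sqrt D).$$

Finally, expand $\|F\|_F^2$ over pairs of channels. By (P1) and Lemma 3.2(c), equal channels contribute $\lesssim r^5dL^{1/4}K^2$.

For distinct channels at positions $z,z'$, split $W_z\cap W_{z'}$ into cells $Z$ according to both short labels. Split each cell into at most $r^{88}$ atoms according to both level-2 labels. On a pair of atoms from one cell, the first two levels give a constant of absolute value at most $dr^4$. Applying Lemma 4.2 at level 3 to each pair of atoms, the cell contributes
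$$\lesssim r^{180}\big(\sqrt d\,|Z|^2+d^{3/2}|Z|\big).$$
Distinct vertices share a short label at fewer than $\ell$ positions. Hence
$$\sum_{z,z',Z}|Z|^2\lesssim L^{5/4}K^2+q^2K,\qquad\sum_{z,z',Z}|Z|\le q^2K.$$
Altogether $\|F\|_F^2\lesssim r^{183}L^{7/4}K^2=o(K^2Q)$.

Take the trace inner product of $G=T+\Delta+F-N$ with the orthogonal projection onto the range of $G$. This gives
$$\operatorname{tr}G\le\sqrt{QD}\,\big(\|T\|_F+\|\Delta\|_F+\|F\|_F\big)+\|N\|_*.$$
It follows that $\|T\|_F\ge(1-o(1))K\sqrt Q$. ∎

## 6 Explicit bipartite Ramsey graphs: Adding a Hadamard level

We now use the parameters for Theorem 1.1. An off-diagonal rectangle has no large trace to exploit, so the variance needs a different argument.

### 6.1 The construction

Let $q_0$ be the power of two for which $\lambda=q/q_0$ lies in $[L\log^2L,\,2L\log^2L)$. Fix a surjective $\mathbb F_2$-linear map $\phi:\mathbb F_q\to\mathbb F_2^{\log q_0}$. The following is a derandomized Gilbert–Varshamov argument, in the style of Porat and Rothschild [PoR].

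**Lemma 6.1.** *In time $n^{2+o(1)}$ one can find nonzero $\gamma_z\in\mathbb F_q$ such that the labels $a_z(x)=\phi(\gamma_zx(z))$ of any two distinct vertices agree in at most $(1+o(1))\lambda$ positions.*

*Proof.* Let $\theta=1/\log L$. Let $I(x,y)$ count the positions chosen so far at which $x(z)\ne y(z)$ but $a_z(x)=a_z(y)$. A random nonzero $\gamma_z$ increases this count with probability at most $1/q_0$. So we can choose each $\gamma_z$ to increase $\sum_{x\ne y}(1+\theta)^{I(x,y)}$ by a factor of at most $1+\theta/q_0$. At the end,
$$I(x,y)\le\frac{2L+\theta\lambda}{\ln(1+\theta)}=(1+o(1))\lambda.$$
There are fewer than $\ell$ further positions with $x(z)=y(z)$. ∎

The label $a_z$ is a function of $b_z$, and each of its values comes from exactly $q^2/q_0$ short labels.

**Construction 6.2.** Let $H$ be a $q_0\times q_0$ Hadamard matrix, and put
$$T(x,y)=\sum_\rho\sigma_\rho(x)\,H(a_z(x),a_z(y))\,\langle V^0_\rho(x),V^1_\rho(y)\rangle.$$
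For each $x$, choose the signs $\sigma_\rho(x)$ by balancing against all $y$. By (P1), this ensures that
$$|T(x,y)|\lesssim\sqrt{QL}\qquad\text{for all }x,y.\tag{4}$$
Output the matrix $M(x,y)=\mathbf 1[T(x,y)>0]$. The total time is $n^{2+o(1)}$.

Fix sets $X,Y$ of $K$ vertices. We need two estimates.

**Lemma 6.3.** $\big|\sum_{X\times Y}T\big|\lesssim r^{1/4}\sqrt{q/L}\,K^2$.

**Lemma 6.4.** $\sum_{X\times Y}T^2\ge0.4\,QK^2$.

*Proof of Theorem 1.1.* Suppose $M$ is constant on $X\times Y$. Then $T$ does not change sign there, so (4) and Lemma 6.3 give
$$\sum T^2\le\max|T|\cdot\Big|\sum T\Big|\lesssim qr^{3/4}K^2.$$
Since $Q=qr$, this contradicts Lemma 6.4. ∎

### 6.2 The mean: Proof of Lemma 6.3

Take $m=L^2r^{12}$. By (P1) and Lemma 3.2(a), terms with a non-unique vertex contribute $\lesssim rLK^2$. By Lemma 4.4, the other terms with a vertex in a heavy bucket contribute $\lesssim r^7L^{3/2}K^2\le\sqrt{q/L}\,K^2$.

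Let $X_{z,a}$ be the set of $m$-good vertices of $X$ with $a_z=a$, and put
$$m_{\rho,a}=\sum_{x\in X_{z,a}}\sigma_\rho(x)V^0_\rho(x).$$
Define $m'_{\rho,a}$ in the same way from $Y$, using side 1 and no signs. Since $\|H\|_{op}=\sqrt{q_0}$, the remaining terms total at most
$$\sqrt{q_0}\Big(\sum_{\rho,a}\|m_{\rho,a}\|^2\Big)^{1/2}\Big(\sum_{\rho,a}\|m'_{\rho,a}\|^2\Big)^{1/2}.$$

Apply Lemma 4.3 with $t=1$ to each $X_{z,a}$. It has at most $q^2/q_0$ cells, so Lemmas 6.1 and 3.2(c) give
$$\sum_{z,a}\bar X_{z,a}^2\lesssim\lambda K^2+qK+q^5P_1^2/q_0\lesssim LK^2,$$
$$\sum_{z,a}C(X_{z,a})\lesssim r^{-6}K^2+q^3P_1^2\lesssim r^{-6}K^2.$$
Hence $\sum\|m_{\rho,a}\|^2\lesssim r^{1/4}K^2$, and the same holds for $m'$. Since $q_0\le q/L$, the lemma follows. ∎

### 6.3 The variance: Proof of Lemma 6.4

Let $R=Qq_0D$. Let $U$ be the $K\times R$ matrix with rows
$$\bigoplus_\rho\sigma_\rho(x)\,\mathbf e_{a_z(x)}\otimes V_\rho^0(x)\qquad(x\in X),$$
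where $\mathbf e_a$ is a standard basis vector of $\mathbb R^{q_0}$. Define $U'$ in the same way from $Y$, using side 1 and no signs. Then
$$T|_{X\times Y}=\sqrt{q_0}\,UOU'^{\,T}$$
for an orthogonal matrix $O$. Define $\varsigma>0$ by $\|U\|_F^2=KQ\sqrt D=R\varsigma^2$. Note that $R\varsigma^4=r\lambda K^2$.

**Claim.** *Each of $U$ and $U'$ has $(1-o(1))R$ singular values that are at least $0.8\varsigma$.*

Assume the claim. Then $OU'^{\,T}$ stretches a subspace of dimension $(1-o(1))R$ by at least $0.8\varsigma$. The matrix $U$ does the same on a subspace of codimension $o(R)$. So their product has $(1-o(1))R$ singular values that are at least $0.64\varsigma^2$. Hence
$$\sum_{X\times Y}T^2\ge0.4\,q_0R\varsigma^4=0.4\,QK^2,$$
as required.

*Proof of the claim.* We treat $U$; the argument for $U'$ is identical. Take $m=L^5$, and let $W_z$ be the set of $m$-good vertices of $X$. Obtain $U_0$ from $U$ by replacing block $\rho$ of row $x$ with zero whenever $x\notin W_z$. By Lemma 3.2,
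$$\|U-U_0\|_F^2=o(R\varsigma^2).$$
We will show that
$$\|U_0^TU_0\|_F^2\le(1+o(1))\,r\lambda K^2.\tag{5}$$

Since $U_0^TU_0$ has trace $(1-o(1))R\varsigma^2$, inequality (5) implies $\|U_0^TU_0-\varsigma^2I\|_F^2=o(R\varsigma^4)$. So all but $o(R)$ singular values of $U_0$ are at least $0.9\varsigma$. Only $o(R)$ singular values of $U-U_0$ exceed $0.1\varsigma$. The claim then follows from Weyl's inequality.

To prove (5), let $X_{z,z',a,a'}$ be the set of $x\in W_z\cap W_{z'}$ with $a_z(x)=a$ and $a_{z'}(x)=a'$. Then
$$\|U_0^TU_0\|_F^2=\sum_{\rho,\rho'}\sum_{a,a'}\Big\|\sum_{x\in X_{z,z',a,a'}}\sigma_\rho(x)\sigma_{\rho'}(x)\,V_\rho(x)\otimes V_{\rho'}(x)\Big\|^2.$$
The buckets that meet $W_z$ have size at most $K/m$, and $q/m\le2r^{14}/L$.

*Equal channels.* These terms sum $\langle V_\rho(x),V_\rho(y)\rangle^2$ over all $\rho$ and all $x,y\in W_z$ with $a_z(x)=a_z(y)$. There are three kinds of pairs.

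- Pairs with $x=y$ contribute at most $QDK=o(K^2)$.
- Distinct vertices in the same bucket contribute at most $dr^4\kappa^2\cdot QK^2/m\lesssim r^{19}K^2$.
- By (P3) and Lemma 6.1, the remaining pairs contribute at most
$$(1+o(1))\,r(\lambda K^2+qK)+(\log L)^{O(1)}QK^2/m.$$

The total is at most $(1+o(1))r\lambda K^2$.

*Distinct channels.* Apply Lemma 4.3 with $t=2$. Each set $X_{z,z',a,a'}$ has at most $(q^2/q_0)^2$ cells. By Lemma 6.1 and $K\ge q^4P_2$,
$$\sum_{z,z',a,a'}\bar X_{z,z',a,a'}^2\lesssim\lambda^2K^2+q^2K+\lambda^2q^8P_2^2\lesssim\lambda^2K^2.$$

Next we bound the sum of the quantities $C(\cdot)$. Count the quadruples $(x,y,z,z')$ in which $x,y\in W_z$ share a bucket at $z$ and $a_{z'}(x)=a_{z'}(y)$. There are at most $2\lambda qK^2/m+q^2K$ of them. For fixed $z,z',b_z$ and $a'$, there are at most $q^2/q_0$ cells. So the added weights $P_2$ contribute $O(q^8P_2^2/q_0)$. Therefore
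$$\sum_{z,z',a,a'}C(X_{z,z',a,a'})\lesssim r^{14}K^2.$$

By Lemma 4.3, distinct channels contribute
$$\lesssim\frac{r^{1/2}\lambda^2K^2}{d}+r^{20}\sqrt d\,K^2\lesssim r^{1/2}\lambda K^2,$$
which is $o(r\lambda K^2)$. This proves (5), the claim, and Lemma 6.4. ∎
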